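\documentclass[10pt, letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Heis}{\mathbb{H}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ANdim}{\operatorname{dim}_{AN}}

\begin{document}

\title{Lipschitz extensions from Carnot groups into jet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Lipschitz extension theorem of Wenger and Young for the jet space Carnot groups $J^k(\R^n)$ to a class of domains whose Nagata dimension can be arbitrarily large compared to $n$. In particular, every partially defined Lipschitz map from the Heisenberg group $\Heis^m$ to $\Heis^n$ extends when $m<n$. This settles the case $(\Heis^1,\Heis^2)$ left open by Balogh, Lang and Pansu, and it decides the extension problem for all pairs of Heisenberg groups other than $(\Heis^{n},\Heis^{n})$ with $n$ even.
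\end{abstract}

\maketitle

\section{Introduction}

A pair $(X,Y)$ of metric spaces has the \emph{Lipschitz extension property} if there is a constant $C$ such that every $\lambda$-Lipschitz map from a subset of $X$ to $Y$ is the restriction of a $C\lambda$-Lipschitz map from $X$ to $Y$. The classical examples have Euclidean targets \cite{K,McS}. Lang and Schlichenmaier \cite{LS} found a general criterion in terms of the Assouad--Nagata dimension $\ANdim$ of the domain and the Lipschitz connectivity of the target. Carnot--Carath\'eodory targets were studied by Gromov \cite{G96}. For the jet spaces $J^k(\R^n)$, which include the Heisenberg groups $\Heis^n=J^1(\R^n)$, Wenger and Young \cite{WY} proved that a Lipschitz map on a closed set $Z\subset X$ extends to $X$ whenever $\ANdim(X\setminus Z)\le n$ or $\ANdim(Z)\le n-1$. This is optimal for Euclidean domains, since $(\R^{n+1},J^k(\R^n))$ does not have the extension property \cite{BF,RW}.

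Much less is known when the domain is sub-Riemannian as well. Balogh and F\"assler \cite{BF} asked which pairs $(\Heis^m,\Heis^n)$ have the extension property. It fails for $m>n$, because $\Heis^m$ contains $\R^m$, and Balogh, Lang and Pansu \cite{BLP} showed that it fails when $m=n$ is odd. The Nagata dimension of a Carnot group is its topological dimension \cite{LR}, so the theorem of Wenger and Young gives a positive answer for $n\ge 2m+1$. To our knowledge no other case has been decided; the first one, $(\Heis^1,\Heis^2)$, is posed as a problem at the end of \cite{BLP}.

The purpose of this paper is to show that only some of the directions of a sub-Riemannian domain have to be counted against $n$. All Carnot groups carry their Carnot--Carath\'eodory metrics. We begin with a special case.

\begin{thm}\label{thm:heis}
Let $1\le m<n$. Then $(\Heis^m,\Heis^n)$ has the Lipschitz extension property. So does $(M,\Heis^n)$, for every closed connected contact manifold $M$ of dimension $2m+1$ with a Carnot--Carath\'eodory metric.
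\end{thm}

For the general statement, let $G$ be a Carnot group with Lie algebra $V_1\oplus V_2\oplus\cdots$. Let $2\rho$ be the largest rank of the skew form $\mu([\cdot,\cdot])$ on $V_1$ as $\mu$ runs over $V_2^*$. Put $D^1=V_1$ and $D^{j+1}=D^j+[D^j,D^j]$, and define
\[
 \nu_1(G):=\dim V_1-\rho,\qquad \nu_k(G):=\dim D^k\quad\text{for $k\ge2$.}
\]

\begin{thm}\label{thm:main}
Let $n,k,p\ge1$, let $W$ be a metric space with $\ANdim(W)\le p$, and let $G$ be a Carnot group such that
\[
 p+\nu_k(G)\le n.
\]
Let $X$ be a metric space and $Z\subset X$ a nonempty closed set such that $X\setminus Z$ admits a bilipschitz embedding into $W\times G$. Then every $\lambda$-Lipschitz map $f:Z\to J^k(\R^n)$ has a $C\lambda$-Lipschitz extension $\bar f:X\to J^k(\R^n)$. The constant $C$ depends only on $n$, $k$, $G$, the implicit constant in $\ANdim(W)$, and the distortion of the embedding. If $k=1$ and $\dim V_1<2n$, then $p=0$ is also allowed.
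\end{thm}

When $G$ is trivial, this is the theorem of Wenger and Young under the hypothesis $\ANdim(X\setminus Z)\le n$. For $X=\R^p\times G$, their theorem yields the extension property only when $p+\dim G\le n$. We always have $\nu_k(G)\le\dim G$. The inequality is strict if the step of $G$ exceeds $2^{k-1}$, so for $k=1$ it is strict for every nonabelian $G$. The gap can be arbitrarily large. For instance, the filiform group $J^l(\R)$ has dimension $l+2$, yet the pairs $(J^l(\R),\Heis^2)$ and $(J^l(\R),J^k(\R^{k+2}))$ have the extension property for all $l$.

Since $\nu_1(\Heis^m)=m$, our bound is sharp for Heisenberg groups in the following sense.

\begin{cor}\label{cor:sharp}
Let $m,n\ge1$.
\begin{enumerate}
\item For $p\ge1$, the pair $(\R^p\times\Heis^m,\Heis^n)$ has the Lipschitz extension property if and only if $p+m\le n$.
\item Unless $m=n$ is even, the pair $(\Heis^m,\Heis^n)$ has the Lipschitz extension property if and only if $m<n$.
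\end{enumerate}
\end{cor}

We do not settle the case where $m=n$ is even, and we do not know whether $\nu_k$ is optimal for a general group $G$.

The constructions of \cite{LS,WY} factor the extension through a simplicial complex whose dimension is governed by that of the domain. This cannot work for $(\Heis^1,\Heis^2)$, where the complex would have dimension $3$. We keep the sub-Riemannian structure of the domain instead. First we construct one bounded, nondegenerate model map on $G$, together with a homotopy from this map to a rescaled copy of itself. Near a point $x\notin Z$ we then superimpose on the given data a copy of the model at a scale much smaller than $d(x,Z)$. At that scale the data are almost constant, so the result is nondegenerate and almost horizontal, and it can be corrected to a horizontal map. Finally, a purely metric argument replaces the factor $\R^p$ by $W$.

Several ingredients come from earlier work. The idea of combining flexibility with dilations to extend Lipschitz maps is due to Gromov \cite[\S3.5]{G96}, and the matching of models at consecutive scales is the counterpart of \cite[Proposition 3.1]{WY}. Unlike \cite{WY}, we rely on Gromov's $h$-principles, which supply the models. For $k=1$ our nondegeneracy condition is Gromov's regularity condition for the contact equation (see \cite{BD}), and the correction uses the proof of Gray's stability theorem \cite{Gray}. For $k\ge2$ it uses Whitney's extension formula \cite{Wh} and folds in the spirit of Po\'enaru \cite{Po}. The last step uses nerves of coverings, as in \cite{LS}.

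\section{Preliminaries}

\subsection{Nagata dimension}
A metric space $W$ satisfies $\ANdim(W)\le p$, with constant $c$, if for every $t>0$ it can be covered by sets of diameter at most $ct$ in such a way that no set of diameter at most $t$ meets more than $p+1$ of them; see \cite{LS}. Products carry the sum of the metrics. We will use that the extension property of $(X,Y)$ passes to subsets of $X$ and is invariant under bilipschitz equivalence.

\subsection{Carnot groups and jet spaces}
Let $G$ be a Carnot group, with dilations $\delta_t$. We identify subspaces of its Lie algebra with left-invariant distributions. The subspaces $D^j$ are graded and nested. So there is a basis $Y_1,\dots,Y_N$ with $Y_a\in V_{w_a}$ such that $Y_1,\dots,Y_r$ is an orthonormal basis of $V_1$ and each $D^j$ is spanned by some of the $Y_a$. For a word $\ba=(a_1,\dots,a_l)$ we write $Y_\ba=Y_{a_1}\cdots Y_{a_l}$ and $w(\ba)=w_{a_1}+\dots+w_{a_l}$. A smooth map between open subsets of Carnot groups is \emph{horizontal} if its differential maps $V_1$ into the first layer of the target.

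The points of $J^k(\R^n)$ are the $k$-jets $j^k_q(P)$ of functions $P$ at points $q\in\R^n$. They have coordinates $q$ and $u_I=\p_IP(q)$ for $|I|\le k$. The Carnot group structure is described in \cite{Wa} and \cite[\S2]{WY}, and we need only two facts about it. First, a tangent vector is horizontal if and only if
\begin{equation}\label{eq:horizontal}
 du_I=\sum_{l=1}^n u_{I+e_l}\,dq_l\qquad\text{for $|I|<k$,}
\end{equation}
and its length is then the Euclidean length of $(dq,(du_I)_{|I|=k})$. Second, for polynomials $P,P'$ of degree at most $k$,
\begin{equation}\label{eq:ballbox}
 d\big(j^k_q(P),j^k_{q'}(P')\big)\asymp|q'-q|+\sum_{|I|\le k}|\p_I(P'-P)(q')|^{1/(k+1-|I|)},
\end{equation}
with constants depending on $n$ and $k$. Indeed, $j^k_q(P)^{-1}j^k_{q'}(P')$ has coordinates $q'-q$ and $\p_I(P'-P)(q')$, and both sides are homogeneous under dilations.

For $k=1$ we use exponential coordinates. Thus $\Heis^n=\R^{2n}\times\R$, with product
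\[
 (u,\tau)(u',\tau')=\big(u+u',\tau+\tau'+\tfrac12\omega(u,u')\big),
\]
where $\omega$ is the standard symplectic form. The horizontal distribution is the kernel of the left-invariant form $\alpha=d\tau-\frac12\omega(u,du)$, and a horizontal vector has length $|du|$. Left translations are affine in these coordinates. For maps $f,g$ into $\Heis^n$ with first components $u_f,u_g$, direct computation gives
\begin{equation}\label{eq:product}
 (f\cdot g)^*\alpha=f^*\alpha+g^*\alpha+\omega(du_f,u_g).
\end{equation}

\subsection{Two $h$-principles}
Let $V,V'$ be contact manifolds of the same dimension. A \emph{contact immersion} is a local diffeomorphism that preserves the contact structures. A \emph{formal contact immersion} is a fiberwise invertible bundle map $TV\to TV'$ that preserves the contact hyperplanes and their conformal symplectic structures. The following is Gromov's local $h$-principle for isocontact immersions; see \cite[\S3.4.3]{G86} and \cite[\S16.1]{EM}.

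\begin{thm}\label{thm:h-contact}
Let $M\subset V$ be a compact submanifold of positive codimension. Every formal contact immersion defined near $M$ is homotopic near $M$, through formal contact immersions, to the differential of a contact immersion. If the differentials of two contact immersions are homotopic in this sense, then the immersions are joined by a smooth path of contact immersions of a neighborhood of $M$.
\end{thm}

\begin{thm}\label{thm:h-partial}
Let $M$ be a closed manifold and $D\subset TM$ a subbundle of rank less than $n$. Every fiberwise injective linear map $D\to\R^n$ is homotopic, through such maps, to $d\Theta|_D$ for some smooth $\Theta:M\to\R^n$. If $d\Theta|_D$ and $d\Theta'|_D$ are homotopic in this sense, then $\Theta$ and $\Theta'$ are joined by a smooth path of maps whose differentials are injective on $D$.
\end{thm}

This is an instance of Gromov's parametric $h$-principle for open ample relations \cite[\S2.4]{G86}, \cite[\S18.4]{EM}. To check ampleness, fix a linear map from a hyperplane of $T_xM$ to $\R^n$. Its extensions to $T_xM$ form an affine space of dimension $n$. Those injective on $D$ form the whole space, the empty set, or the complement of an affine subspace of dimension $\operatorname{rank}D-1\le n-2$.

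\section{Self-similar maps from Carnot groups}

A smooth family $(u_\sigma)_{\sigma\in\R}$ of vector-valued functions on $G$ will be called \emph{self-similar of weight $w$} if
\[
 u_{\sigma+1}=2^w\,u_\sigma\circ\delta_{1/2}
\]
and every derivative $\p_\sigma^jY_\ba u$, including $u$ itself, is bounded on $[-1,0]\times G$. In this case
\begin{equation}\label{eq:selfsimilar}
 |\p_\sigma^jY_\ba u_\sigma|\le C_{j,\ba}\,2^{\sigma(w-w(\ba))}\qquad\text{for all $\sigma\in\R$.}
\end{equation}

\begin{prop}\label{prop:model1}
Suppose that $\nu_1(G)\le n$ and $\dim V_1<2n$. Then there are horizontal maps $F_\sigma=(u_\sigma,\tau_\sigma):G\to\Heis^n$ and a constant $c>0$ such that $(u_\sigma)$ and $(\tau_\sigma)$ are self-similar of weights $1$ and $2$, and $|Yu_\sigma|\ge c|Y|$ for all $Y\in V_1$ and $\sigma\in\R$.
\end{prop}

\begin{proof}
Choose $\mu\in V_2^*$ such that $\mu([\cdot,\cdot])$ has rank $2\rho$, and let $e_1,e_1',\dots,e_n,e_n'$ be a symplectic basis of $\R^{2n}$. We have $\rho\le r-\rho\le n$. By the normal form of skew forms, there is a linear isomorphism from $V_1$ onto the span of $e_1,\dots,e_{r-\rho},e'_1,\dots,e'_\rho$ that pulls $\omega$ back to $\mu([\cdot,\cdot])$. Together with $\mu$ on $V_2$ and zero on the higher layers, it defines a homomorphism $\phi:G\to\Heis^n$ that commutes with dilations. Since $2\rho\le r<2n$, the image of $\phi$ lies in the subgroup $K$ on which the $e_n'$-coordinate vanishes.

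Let $\Gamma\subset K$ consist of the points $(u,\tau)$ such that $u$ has integer coordinates and $2\tau\in\Z$. Then $V=\Gamma\backslash\Heis^n$ is a contact manifold and $M=\Gamma\backslash K$ is a compact hypersurface in $V$. As $\delta_2(\Gamma)\subset\Gamma$, the dilation $\delta_2$ induces a contact immersion $V\to V$ that preserves $M$.

Let $\Lambda:TV\to T\Heis^n$ be the formal contact immersion that covers the constant map $0$ and is the identity in left-invariant frames. By Theorem~\ref{thm:h-contact} there is a contact immersion $\Psi_0$, from a neighborhood of $M$ to $\Heis^n$, such that $d\Psi_0$ is homotopic to $\Lambda$. Put $\Psi_{-1}=\delta_{1/2}\circ\Psi_0\circ\delta_2$. Then $d\Psi_{-1}$ is homotopic to $d\delta_{1/2}\circ\Lambda\circ d\delta_2=\Lambda$. So the same theorem gives a smooth path $(\Psi_\sigma)_{\sigma\in[-1,0]}$ of contact immersions near $M$, which we may take to be stationary near its endpoints.

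For $\sigma\in[-1,0]$, let $F_\sigma$ be the composition of $\phi$, the projection $K\to M$, and $\Psi_\sigma$. Then $F_0=\delta_2\circ F_{-1}\circ\delta_{1/2}$, so the rule $F_{\sigma+1}=\delta_2\circ F_\sigma\circ\delta_{1/2}$ extends the family smoothly to all $\sigma$. Each $F_\sigma$ is horizontal, and $du_\sigma$ is injective on $V_1$. The fields $Y_a$ are related to smooth vector fields on $M$. Hence, for $\sigma\in[-1,0]$, both the upper bounds and the lower bound follow from the compactness of $[-1,0]\times M$. The lower bound persists for all $\sigma$ because $Yu_{\sigma+1}=(Yu_\sigma)\circ\delta_{1/2}$ for $Y\in V_1$.
\end{proof}

\begin{prop}\label{prop:modelk}
Suppose that $n=\dim D^k+1$. Then there are self-similar families $\Theta_\sigma,\bn_\sigma:G\to\R^n$, of weights $1$ and $0$, such that the $n\times n$ matrix with columns
\[
 \bn_\sigma\quad\text{and}\quad 2^{\sigma(w_a-1)}Y_a\Theta_\sigma\quad(Y_a\in D^k)
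\]
is invertible, with inverse bounded on $\R\times G$.
\end{prop}

\begin{proof}
Since $G$ need not have a lattice, we first enlarge it. Consider the space of polynomials on $G$, in exponential coordinates, whose weighted degree is at most the step of $G$. The Lie algebra of $G$ acts faithfully on this space, and $V_j$ lowers the degree by $j$. Let $G'$ be the group of operators of the form $\id+T$, where $T$ lowers the degree. Let $\Gamma\subset G'$ be the subgroup of operators with integer matrices in the monomial basis. Then $G\subset G'$, and $M=\Gamma\backslash G'$ is compact. The dilation $\delta_2$ extends to the automorphism of $G'$ that multiplies the matrix entries lowering the degree by $j$ by $2^j$. This automorphism maps $\Gamma$ into itself and so induces a map $\delta_2:M\to M$.

The subspace $D^k$ defines a trivialized subbundle of $TM$, on which $d\delta_2$ acts by a constant invertible matrix. By Theorem~\ref{thm:h-partial} there is $\Theta_0:M\to\R^n$ such that $d\Theta_0|_{D^k}$ is a null-homotopic map from $M$ to the space of linear injections $D^k\to\R^n$. The map $\Theta_{-1}=\frac12\Theta_0\circ\delta_2$ has the same property. The space of injections is connected, so Theorem~\ref{thm:h-partial} gives a path $(\Theta_\sigma)_{\sigma\in[-1,0]}$ of maps whose differentials are injective on $D^k$. We make it stationary near its endpoints, compose with $G\to M$, and extend by the rule $\Theta_{\sigma+1}=2\Theta_\sigma\circ\delta_{1/2}$.

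Let $\bn_\sigma$ be the unit vector that is orthogonal to the vectors $Y_a\Theta_\sigma$, $Y_a\in D^k$, and completes them to a positively oriented basis. The matrix in the statement takes the same value at $(\sigma+1,\delta_2x)$ as at $(\sigma,x)$. All bounds therefore follow from the compactness of $[-1,0]\times M$.
\end{proof}

\section{Lipschitz extensions from Carnot groups}

In this section we prove the following two results.

\begin{prop}\label{prop:ext1}
If $\nu_1(G)\le n$ and $\dim V_1<2n$, then $(G,\Heis^n)$ has the Lipschitz extension property.
\end{prop}

\begin{prop}\label{prop:extk}
Let $G_1$ be a Carnot group, let $G=\R\times G_1$, and let $n=\dim D^k(G_1)+1$. Then $(G,J^k(\R^n))$ has the Lipschitz extension property.
\end{prop}

\subsection{Whitney decompositions}
Let $Z\subset G$ be nonempty and let $f:Z\to J^k(\R^n)$ be Lipschitz. Since the target is complete, we may assume that $Z$ is closed. Put $U=G\setminus Z$. Let $\eps\in(0,\frac12)$ be a small number, which will depend only on $G$, $n$ and $k$. After composing with a dilation we may assume that $f$ is $\eps^2$-Lipschitz, and it suffices to find a $C$-Lipschitz extension. Throughout this section, constants do not depend on $Z$, $f$ or $\eps$.

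For each $\ell\in2^\Z$ choose a maximal $\ell$-separated subset of $\{10\ell\le d(\cdot,Z)<20\ell\}$. We obtain points $x_i$ and radii $\ell_i$ such that the balls $B_i=B(x_i,\ell_i)$ cover $U$. On $B_i^+=B(x_i,5\ell_i)$ we have $5\ell_i<d(\cdot,Z)<25\ell_i$. Hence $\ell_i/\ell_j\in[\frac14,4]$ whenever $B_i^+$ meets $B_j^+$. Since $G$ is doubling, the balls $B_i^+$ are locally finite in $U$ and have bounded overlap.

Put $s_i=\eps\ell_i$. Choose $z_i\in Z$ with $d(x_i,z_i)<20\ell_i$ and put $y_i=f(z_i)$. Then
\begin{equation}\label{eq:data}
 d(y_i,y_j)\le C\eps s_i\qquad\text{whenever $B_i^+\cap B_j^+\neq\emptyset$.}
\end{equation}

Let $b_i:G\to[0,1]$ be smooth functions that are equal to $1$ on $B_i$, are supported in $B(x_i,4\ell_i)$, and satisfy
\begin{equation}\label{eq:bump}
 |Y_\ba b_i|\le C_\ba\,\eps\,s_i^{-w(\ba)}\qquad\text{for every nonempty word $\ba$.}
\end{equation}
Translates of a fixed bump function, dilated by $\ell_i$, have these properties. Define on $U$
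\[
 \varphi_i=b_i\Big/\sum_jb_j,\qquad \sigma=\sum_i\varphi_i\log_2s_i,\qquad s=2^\sigma.
\]
Then $s/s_i\in[\frac14,4]$ on $B_i^+$.

For a smooth function $u$ and a positive function $\mu$, we write $u=O(\mu)$ if
\[
 |Y_\ba u|\le C_\ba\,\mu\,s^{-w(\ba)}\qquad\text{for every word $\ba$, including the empty one.}
\]
On $B_i^+$ we have $\sigma-\log_2s_i=\sum_j\varphi_j\log_2(s_j/s_i)$. So \eqref{eq:bump} gives
\begin{equation}\label{eq:slow}
 Y_a\varphi_i=O(\eps s^{-w_a}),\qquad Y_a\sigma=O(\eps s^{-w_a}),
\end{equation}
and $s^j=O(s^j)$ for every integer $j$. Given a family $(u_\sigma)$, we write $\tilde u(x)=u_{\sigma(x)}(x)$. If the family is self-similar of weight $w$, then \eqref{eq:selfsimilar}, \eqref{eq:slow} and the chain rule give
\begin{equation}\label{eq:frozen}
 \tilde u=O(s^w),\qquad Y_a\tilde u=\widetilde{Y_au}+O(\eps s^{w-w_a}).
\end{equation}

\begin{lem}\label{lem:enough}
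Let $\bar f:U\to J^k(\R^n)$ be a smooth horizontal map such that $|d\bar f(Y_a)|\le C$ for $a\le r$, and $d(\bar f,y_i)\le Cs_i$ on $B_i$. Then $\bar f$ and $f$ together define a $C'$-Lipschitz map on $G$.
\end{lem}

\begin{proof}
For $x\in B_i$ and $z\in Z$ we have $d(x,z)\ge9\ell_i$, and hence
\[
 d(\bar f(x),f(z))\le Cs_i+d(z_i,z)\le C'd(x,z).
\]
Now let $x,x'\in U$. If $d(x,x')\ge d(x,Z)$, we compare $\bar f(x)$ and $\bar f(x')$ with the value of $f$ at a point of $Z$ nearest to $x$. Otherwise, almost shortest horizontal curves from $x$ to $x'$ stay in $U$, and we integrate the bound on $d\bar f$ along them.
\end{proof}

\subsection{Heisenberg targets}

\begin{proof}[Proof of Proposition~\ref{prop:ext1}]
We begin with a map that is almost horizontal. Let $F_\sigma=(u_\sigma,\tau_\sigma)$ be as in Proposition~\ref{prop:model1}. Put $y=\sum_i\varphi_iy_i$, the sum being taken in exponential coordinates, and define $f_0=y\cdot\tilde F$. Left translations are affine, so on $B_i^+$ we have, by \eqref{eq:data},
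\[
 y_i^{-1}y=\sum_j\varphi_j\,y_i^{-1}y_j=\big(O(\eps s),O(\eps s^2)\big).
\]
In particular $d(f_0,y_i)\le Cs$ on $B_i^+$.

Let $u_0$ be the first component of $f_0$. We apply \eqref{eq:product} and \eqref{eq:frozen}, and use that $\alpha$ is left-invariant and that each $F_\sigma$ is horizontal. This gives
\begin{equation}\label{eq:approx}
 f_0^*\alpha(Y_a)=O(\eps s),\qquad Y_au_0=\widetilde{Y_au}+O(\eps)\qquad\text{for $a\le r$.}
\end{equation}
For small $\eps$, the matrix with columns $Y_1u_0,\dots,Y_ru_0$ is thus $O(1)$ and uniformly injective. For $v\in\R^N$, let $A(x)v\in\R^{2n}$ be the vector of least norm such that
\begin{equation}\label{eq:A}
 \omega(Y_au_0,Av)=v_a\qquad\text{for $a\le r$.}
\end{equation}
It depends linearly on $v$, and $A=O(1)$.

Give $U$ the Riemannian metric in which the fields $E_a=s^{w_a}Y_a$ are orthonormal, and let $\theta^1,\dots,\theta^N$ be the dual coframe. The fields $E_a$ map $O(1)$ functions to $O(1)$ functions. By \eqref{eq:slow} and the grading, the brackets $[E_a,E_b]$ have $O(1)$ coefficients in this frame. The metric is complete. Indeed, $\sigma$ is bounded along any curve of finite length, so the curve stays away from $Z$ and has finite length in a left-invariant Riemannian metric on $G$.

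Next we reformulate the equation that we want to solve. On $\hat U=U\times\R^N\times\R$, with points $(x,v,h)$, define
\[
 \Phi(x,v,h)=f_0(x)\cdot\big(sAv,\,s^2h\big).
\]
Put $\beta=\sum_{a\le r}s^{-2}f_0^*\alpha(E_a)\,\theta^a$, whose coefficients are $O(\eps)$ by \eqref{eq:approx}. For $t\in[0,1]$ let
\[
 \gamma_t=dh+2h\,d\ln s+\sum_{a=1}^Nv_a\theta^a-\tfrac12\,\omega\big(Av,d(Av)\big)+t\beta.
\]
By \eqref{eq:product} and \eqref{eq:A},
\[
 s^{-2}\Phi^*\alpha\equiv\gamma_1\quad\text{modulo }\theta^{r+1},\dots,\theta^N.
\]
Consequently, if $\gamma_1$ pulls back to zero under a section $x\mapsto(x,v(x),h(x))$, then $x\mapsto\Phi(x,v(x),h(x))$ is horizontal.

We find such a section by Gray's method, working in the frame $(E_a,\p_{v_a},\p_h)$ of $\hat U$. Where $|v|+|h|\le1$, the coefficients of $\gamma_t$ are bounded, and so are their iterated derivatives along the frame. At points of the zero section $\{v=0,h=0\}$ we have $\gamma_0=dh$ and
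\[
 d\gamma_0|_{\ker dh}=\sum_adv_a\wedge\theta^a+\sum_{a,b}c_{ab}\,dv_a\wedge dv_b
\]
with bounded coefficients $c_{ab}$. This form is nondegenerate, with bounded inverse. Hence there is $c>0$ such that, for $\eps\le c$ and $|v|+|h|\le c$, each $\gamma_t$ is a contact form and $d\gamma_t|_{\ker\gamma_t}$ has uniformly bounded inverse.

On this region define the vector field $\xi_t\in\ker\gamma_t$ by requiring that $\beta+\iota_{\xi_t}d\gamma_t$ vanish on $\ker\gamma_t$. The coefficients of $\xi_t$ and their first derivatives along the frame are bounded by $C\eps$. By completeness, for small $\eps$ the flow of $\xi_t$ moves the zero section through maps $\psi_t:U\to\hat U$, $t\in[0,1]$, along which $|v|+|h|\le C\eps$. We have
\[
 \frac{d}{dt}\psi_t^*\gamma_t=\psi_t^*\big(\beta+\iota_{\xi_t}d\gamma_t\big),
\]
and the right side is a function times $\psi_t^*\gamma_t$. Since $\psi_0^*\gamma_0=0$, it follows that $\psi_1^*\gamma_1=0$.

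The brackets of $\xi_t$ with the frame fields have length at most $C\eps$. By Gronwall's inequality, the matrix of $d\psi_1$ in our frames differs from that of $d\psi_0$ by at most $C\eps$. So for small $\eps$ the $U$-component of $\psi_1$ is a local diffeomorphism that shrinks lengths by a factor of at most $2$. As $U$ is complete, it is a covering map on each component of $U$. It is homotopic to the identity, and is therefore a diffeomorphism of $U$. Thus $\psi_1(U)$ is the image of a section $(x,v(x),h(x))$ with $|v|$, $|h|$ and $|E_av|$ at most $C\eps$.

The map $\bar f(x)=\Phi(x,v(x),h(x))$ is horizontal. Its first component is $u_0+sAv$, and the derivatives of this along $Y_a=s^{-1}E_a$, $a\le r$, are bounded. Moreover $d(\bar f,f_0)\le Cs$. Lemma~\ref{lem:enough} completes the proof.
\end{proof}

\subsection{Higher jets}
For $k\ge2$ we first choose the $\R^n$-component of the extension. The remaining problem is linear, and it is solved by the next lemma.

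\begin{lem}\label{lem:lift}
Let $Q$ be a smooth map from an open subset of a Carnot group to $\R^n$ such that $dQ$ is injective on $D^k$, and let $\varphi$ be a smooth function on the same set. There are unique smooth functions $S_0=\varphi,S_1,\dots,S_k$, where $S_j$ takes values in the symmetric $j$-linear forms on $\R^n$, such that for $0\le j<k$:
\begin{enumerate}
\item[(a)] $YS_j=S_{j+1}(YQ,\,\cdot\,)$ for all $Y\in D^{k-j}$;
\item[(b)] $S_{j+1}$ vanishes when all of its arguments are orthogonal to $dQ(D^{k-j})$.
\end{enumerate}
Suppose moreover that at some point, for some number $s>0$, we have $|\varphi|\le1$ and
\[
 |Y_\ba Q|\le Ls^{1-w(\ba)},\qquad|Y_\ba\varphi|\le Ls^{-w(\ba)}
\]
for all nonempty words of length at most $k+1$, and that the matrix with columns $s^{w_a-1}Y_aQ$, $Y_a\in D^k$, has a left inverse of norm at most $L$. Then at that point
\begin{equation}\label{eq:liftbounds}
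 |S_j|\le Cs^{-j}\quad(j\le k),\qquad|Y_aS_k|\le Cs^{-k-1}\quad(a\le r),
\end{equation}
where $C$ depends only on $L$, $k$, $n$ and the group.
\end{lem}

\begin{proof}
Suppose that $S_0,\dots,S_j$ have been constructed, and let $P=dQ(D^{k-j})$. Condition (a) prescribes $S_{j+1}$ when one argument lies in $P$, and (b) prescribes it when all arguments lie in $P^\perp$. These prescriptions define a symmetric form provided that
\begin{equation}\label{eq:symmetry}
 (YS_j)(Y'Q,\,\cdot\,)=(Y'S_j)(YQ,\,\cdot\,)\qquad\text{for $Y,Y'\in D^{k-j}$.}
\end{equation}
There is nothing to check if $j=0$. If $j\ge1$, differentiate the identity $Y'S_{j-1}=S_j(Y'Q,\,\cdot\,)$ along $Y$ and antisymmetrize in $Y$ and $Y'$. This gives
\[
 [Y,Y']S_{j-1}=S_j([Y,Y']Q,\,\cdot\,)+(YS_j)(Y'Q,\,\cdot\,)-(Y'S_j)(YQ,\,\cdot\,).
\]
Since $[Y,Y']\in D^{k-j+1}$, the left side equals the first term on the right. This proves \eqref{eq:symmetry}.

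For the estimates we may assume $s=1$. Indeed, replacing $Q$ and $\varphi$ by $s^{-1}Q\circ\delta_s$ and $\varphi\circ\delta_s$ replaces $S_j$ by $s^jS_j\circ\delta_s$. By construction, $S_{j+1}$ is linear in the first derivatives of $S_j$, with coefficients that are smooth functions of the injective matrix $(Y_aQ)_{Y_a\in D^k}$. So \eqref{eq:liftbounds} follows by induction.
\end{proof}

We call $(S_j)$ the \emph{lift} of $\varphi$ with respect to $Q$. It is local and linear in $\varphi$, and the lift of $1$ is $(1,0,\dots,0)$. By uniqueness, lifting commutes with local diffeomorphisms that preserve each distribution $D^j$.

In Proposition~\ref{prop:extk} we have $\dim D^k(G)=n$, so we cannot expect $dQ$ to be injective on $D^k$ everywhere. We will let $Q$ fold in the direction of the factor $\R$, and make the partition of unity constant in this direction near the folds.

\begin{proof}[Proof of Proposition~\ref{prop:extk}]
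Write points of $G$ as $x=(t,g)$, and note that $D^j(G)=\R\p_t\oplus D^j(G_1)$. We use the basis consisting of $\p_t$ and the basis of $G_1$. Let
\[
 \Delta=\tfrac12+\Z+[-\tfrac1{40},\tfrac1{40}],\qquad\Delta'=\tfrac12+\Z+[-\tfrac1{20},\tfrac1{20}].
\]
The sets $\Delta'$, $2\Delta'$ and $4\Delta'$ are pairwise disjoint. Choose a smooth function $\kappa$ with $\kappa(t+1)=\kappa(t)+1$, $|\kappa(t)-t|\le1$ and $\supp\kappa'\subset\Delta$. Choose a smooth $1$-periodic function $\zeta$, supported in $\Delta'$, with $\zeta'=1$ on $\Delta$.

Let $b_i^-,b_i^+:G\to[0,1]$ be translates of two fixed bump functions, dilated by $\ell_i$. We require that $b_i^-$ equal $1$ on $B(x_i,2\ell_i)$ and be supported in $B(x_i,3\ell_i)$, and that $b_i^+$ equal $1$ on $B(x_i,4\ell_i)$ and be supported in $B_i^+$. To define $\varphi_i$ and $\sigma$, we use
\[
 b_i(t,g)=b_i^-\big(s_i\kappa(t/s_i),g\big).
\]
These functions have the required supports because $s_i<\ell_i/2$. They satisfy \eqref{eq:bump} because each term produced by the chain rule contains a derivative of $b_i^-$, and hence a factor $s_i/\ell_i=\eps$. Outside the relatively closed set
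\[
 \mathcal E=\bigcup_i\,\{(t,g)\in\supp b_i:\ t/s_i\in\Delta\}\subset U,
\]
all the functions $\varphi_i$ are locally independent of $t$.

For a small $\eta>0$, to be chosen before $\eps$, put
\[
 h=\eta\sum_jb_j^+s_j\,\zeta(t/s_j).
\]
Then $h=O(\eta s)$. Suppose that $(t,g)\in\supp b_i$ and $t/s_i\in\Delta$. If $(t,g)\in B_j^+$, then either $s_j=s_i$ and $\zeta'(t/s_j)=1$, or $s_j\ne s_i$ and $t/s_j\notin\Delta'$. Since $b_i^+(t,g)=1$, it follows that $\p_th\ge\eta(1-C\eps)$ on $\mathcal E$. So for small $\eps$ the open sets
\[
 U_1=\{\p_th>\eta/2\},\qquad U_2=U\setminus\mathcal E
\]
cover $U$.

Write $y_i=j^k_{q_i}(P_i)$, where $P_i$ is a polynomial of degree at most $k$, and put $q=\sum_i\varphi_iq_i$. By \eqref{eq:data}, $q-q_i=O(\eps s)$ on $B_i^+$. Let $\Theta_\sigma$ and $\bn_\sigma$ be given by Proposition~\ref{prop:modelk} for $G_1$, regarded as functions on $G$, and define
\[
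 Q=q+\tilde\Theta+h\,\tilde\bn.
\]
Then $Q-q_i=O(s)$ on $B_i^+$. By \eqref{eq:frozen}, for $Y_a\in D^k(G_1)$,
\begin{equation}\label{eq:columns}
 s^{w_a-1}Y_aQ=s^{w_a-1}\widetilde{Y_a\Theta}+O(\eta+\eps),\qquad\p_tQ=(\p_th)\,\tilde\bn+O(\eps).
\end{equation}
We now fix $\eta$ small, and then $\eps$ small compared to $\eta$. From here on, constants may depend on $\eta$. By \eqref{eq:columns} and Proposition~\ref{prop:modelk}, all the hypotheses of Lemma~\ref{lem:lift} hold on $U_1$ for $Q$ and $\varphi_i$, with a uniform $L$. Let $(S^i_j)_j$ be the lift of $\varphi_i$ on $U_1$.

Near a point $x_0\in U_2$, the functions $\varphi_i$, $q$, $\sigma$, $\tilde\Theta$ and $\tilde\bn$ depend on $g$ alone. There we have $Q=Q'\circ\Xi$, where
\[
 \Xi(t,g)=(h(t,g),g),\qquad Q'(t,g)=q(g)+\tilde\Theta(g)+t\,\tilde\bn(g).
\]
At $\Xi(x_0)$ we have $|t|\le C\eta s(x_0)$. So the first estimate in \eqref{eq:columns} holds for $Q'$ at this point, while $\p_tQ'=\tilde\bn$. Hence the hypotheses of Lemma~\ref{lem:lift} hold at $\Xi(x_0)$ for $Q'$ and $\varphi_i(g)$, with $s=s(x_0)$. Near $x_0$, we define $(S_j^i)_j$ as the composition of the resulting lift with $\Xi$.

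On $U_1\cap U_2$ the map $\Xi$ is a local diffeomorphism that preserves each $D^j(G)$. So the two definitions agree, and $S^i_j$ is a smooth function on $U$. Moreover, $\Xi$ is horizontal and its differential is bounded on $V_1$. Therefore, on all of $U$, the functions $S^i_j$ satisfy \eqref{eq:liftbounds}, and they satisfy (a) for $Y\in V_1$.

For $x\in U$ define polynomials in $\xi\in\R^n$ by
\[
 \Phi_{i,x}(\xi)=\sum_{j=0}^k\frac1{j!}S^i_j(x)\big(\xi-Q(x),\dots,\xi-Q(x)\big),\qquad R_x=\sum_i\Phi_{i,x}P_i,
\]
and let $\bar f(x)=j^k_{Q(x)}(R_x)$. We have $\sum_i\Phi_{i,x}=1$, and $\Phi_{i,x}=0$ unless $x\in\supp\varphi_i$. Let $Y\in V_1$ be a unit vector, acting on the variable $x$. By (a), the derivative of $\Phi_{i,x}$ telescopes to
\begin{equation}\label{eq:telescope}
 Y\Phi_{i,x}(\xi)=\frac1{k!}(YS^i_k)\big(\xi-Q(x),\dots,\xi-Q(x)\big).
\end{equation}
The coordinate $u_I$ of $\bar f$ satisfies
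\begin{equation}\label{eq:uI}
 Yu_I=\sum_l(\p_{I+e_l}R_x)(Q)\,YQ_l+\p_I(YR_x)(Q).
\end{equation}
By \eqref{eq:telescope}, the last term vanishes for $|I|<k$. So $\bar f$ satisfies \eqref{eq:horizontal}, and it is horizontal.

Finally, let $x\in B_i$. If $x\in\supp\varphi_j$, then $|Q(x)-q_j|\le Cs$. So \eqref{eq:ballbox}, \eqref{eq:data} and Taylor's formula give $|\p_I(P_j-P_i)(Q(x))|\le Cs^{k+1-|I|}$. Now
\[
 R_x-P_i=\sum_j\Phi_{j,x}(P_j-P_i),\qquad YR_x=\sum_j(Y\Phi_{j,x})(P_j-P_i).
\]
The Leibniz rule, \eqref{eq:liftbounds} and \eqref{eq:telescope} yield
\[
 |\p_I(R_x-P_i)(Q)|\le Cs^{k+1-|I|}\quad(|I|\le k+1),\qquad|\p_I(YR_x)(Q)|\le C\quad(|I|=k).
\]
By \eqref{eq:ballbox}, the first bound gives $d(\bar f(x),y_i)\le Cs$. Since $P_i$ has degree at most $k$ and $|YQ|\le C$, the two bounds together show that \eqref{eq:uI} is bounded for $|I|=k$. Thus $|d\bar f(Y)|\le C$, and Lemma~\ref{lem:enough} applies.
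\end{proof}

\section{Proof of the main results}

To pass from $\R^p\times G$ to $W\times G$ we use the following general fact.

\begin{thm}\label{thm:transfer}
Let $E$, $W$ and $Y$ be metric spaces such that $Y$ is complete and $\ANdim(W)\le p$ with constant $c$. If $(\R^p\times E,Y)$ has the Lipschitz extension property, then so does $(W\times E,Y)$, with a constant depending only on $p$, $c$ and the extension constant of $(\R^p\times E,Y)$.
\end{thm}

In the proof, $C$ denotes constants depending only on these data. Let $\Sigma$ be a simplicial complex of dimension at most $p$, and let $s>0$. We describe points of $\Sigma$ by their barycentric coordinates $a=(a_v)$ and use the metric $|a-a'|=s\sum_v|a_v-a'_v|$. A subset $\cA\subset\Sigma\times E$ is \emph{simplicial} if each slice $\{a:(a,e)\in\cA\}$ is a subcomplex. Its \emph{cells} are the sets $\cA\cap(T\times E)$, where $T$ is a simplex.

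If $|a-a'|<2s$, then the coordinatewise minimum of $a$ and $a'$ is nonzero. Normalizing it gives a point $a\wedge a'\in\Sigma$. This point lies in every simplex that contains $a$ or $a'$, and it is within distance $|a-a'|$ of both. Suppose that a map $h$ is $L$-Lipschitz on each cell of a simplicial set. Passing through $(a\wedge a',e')$, we find that
\begin{equation}\label{eq:cells}
 d\big(h(a,e),h(a',e')\big)\le2L\big(|a-a'|+d(e,e')\big)\qquad\text{if $|a-a'|<2s$.}
\end{equation}

\begin{lem}\label{lem:cells}
Let $\cA\subset\cB\subset\Sigma\times E$ be simplicial sets. Let $y:\cB\to Y$ be a map that is $L$-Lipschitz on each cell of $\cA$ and satisfies
\begin{equation}\label{eq:coarse}
 d(y(\xi),y(\xi'))\le L\big(s+d(\xi,\xi')\big)
\end{equation}
on each cell of $\cB$. Then there is a map $h:\cB\to Y$ that is $CL$-Lipschitz on each cell, agrees with $y$ on $\cA$, and satisfies $d(h,y)\le CLs$.
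\end{lem}

\begin{proof}
For each vertex $v$, add to $\cA$ a maximal subset of $\cB\cap(\{v\}\times E)$ whose points are at distance at least $s$ from each other and from $\cA\cap(\{v\}\times E)$. Call the resulting simplicial set $\cA_{-1}$. Since $\cA$ is simplicial, each added point is at distance at least $s$ from all other points of $\cA_{-1}$. So $h:=y$ is $2L$-Lipschitz on the cells of $\cA_{-1}$.

For $0\le l\le p$, let $\cA_l$ be the union of $\cA_{-1}$ and the part of $\cB$ over the $l$-skeleton. Suppose that $h$ has been defined on $\cA_{l-1}$ with the required properties. Each $l$-simplex $T$ embeds in $\R^p$ with bounded distortion. So we may extend $h$ from $\cA_{l-1}\cap(T\times E)$ to a $CL$-Lipschitz map on $\cB\cap(T\times E)$. This defines $h$ on $\cA_l$. Every point of $\cB\cap(T\times E)$ is within $3s$ of $\cA_{-1}\cap(T\times E)$, so we still have $d(h,y)\le CLs$.

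Let $\xi=(a,e)$ and $\xi'=(a',e')$ lie in one cell of $\cA_l$. If both lie in $\cA_{l-1}$, the Lipschitz estimate holds by induction, so assume that $a$ lies in an $l$-simplex $T$. If $|a-a'|\ge2s$, the estimate follows from \eqref{eq:coarse} and the bound on $d(h,y)$. Otherwise let $\xi''=(a\wedge a',e')$. Then $\xi$ and $\xi''$ both lie over $T$. The points $\xi''$ and $\xi'$ lie either over a common $l$-simplex or in a common cell of $\cA_{l-1}$. The triangle inequality completes the induction, and $\cA_p=\cB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We may assume that $Z\subset W\times E$ is nonempty and closed and, after rescaling $Y$, that $f:Z\to Y$ is $1$-Lipschitz.

Let $R=3(c+1)$ and $s_j=R^j$ for $j\in\Z$. Take a covering $(B_v)$ of $W$ as in the definition of the Nagata dimension, for $t=s_j/(c+1)$, and let $U_v$ be the open $t/2$-neighborhood of $B_v$. The sets $U_v$ have diameter at most $s_j$, and each point lies in at most $p+1$ of them. Let $\Sigma_j$ be their nerve, metrized with $s=s_j$, and choose points $w_v\in U_v$. Normalizing the functions $\max\{0,t/2-d(\cdot,B_v)\}$ gives a $C$-Lipschitz map $\pi_j:W\to\Sigma_j$.

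Since $s_{j-1}<t/2$, each set of the $(j-1)$-st covering is contained in a set of the $j$-th. Choosing such a set defines a simplicial map $\tau_{j-1}:\Sigma_{j-1}\to\Sigma_j$, which is $R$-Lipschitz. For $w\in W$, both $\pi_j(w)$ and $\tau_{j-1}\pi_{j-1}(w)$ lie in the simplex spanned by the vertices $v$ with $w\in U_v$.

Consider the set of $(a,e)\in\Sigma_j\times E$ such that $d((w_v,e),Z)\le5s_{j+1}$ for all $v$ with $a_v>0$, and call it $\cB_j$. Let $\cB_j^-$ and $\cB_j^+$ be the subsets on which all these distances are at most $5s_j$ and at least $2s_{j+1}$, respectively. The three sets are simplicial, and $\tau_j\times\id$ maps $\cB_j$ into $\cB_{j+1}$. The distance from $\cB_j^-$ to $\cB_j^+$ is at least $s_j$. Indeed, if $|a-a'|<2s_j$, then $a$ and $a'$ have a common vertex in their supports, and $2s_{j+1}-5s_j\ge s_j$.

Say that a map $y:\cB_j\to Y$ \emph{follows $f$} if
\[
 d(y(a,e),f(z))\le C\big(s_j+d((w_v,e),z)\big)\qquad\text{whenever $a_v>0$ and $z\in Z$.}
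\]
Such maps exist: let $y(a,e)$ be the value of $f$ at a point within $6s_{j+1}$ of one of the points $(w_v,e)$ with $a_v>0$. Comparing with a value of this kind shows that every map that follows $f$ satisfies \eqref{eq:coarse} with $L=C$.

We apply Lemma~\ref{lem:cells} twice. With $\cA=\emptyset$, it gives maps $g_j:\cB_j\to Y$ that follow $f$ and are $C$-Lipschitz on cells. Next take $\cA=\cB_j^-\cup\cB_j^+$, and let $y$ be $g_{j+1}\circ(\tau_j\times\id)$ on $\cB_j^+$ and $g_j$ elsewhere. This map follows $f$. It is $C$-Lipschitz on the cells of $\cA$ because $\cB_j^-$ and $\cB_j^+$ are $s_j$-separated. We obtain maps $h_j:\cB_j\to Y$ that follow $f$, are $C$-Lipschitz on cells, and satisfy
\[
 h_j=g_j\ \text{ on $\cB_j^-$},\qquad h_j=g_{j+1}\circ(\tau_j\times\id)\ \text{ on $\cB_j^+$.}
\]

Let $X_j=\{x\in W\times E:3s_j\le d(x,Z)\le4s_{j+1}\}$. For $x=(w,e)\in X_j$, put $\chi=\min\{1,\max\{0,d(x,Z)/s_j-4\}\}$ and
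\[
 \Pi_j(x)=(1-\chi)\,\tau_{j-1}\pi_{j-1}(w)+\chi\,\pi_j(w),\qquad\bar f(x)=h_j(\Pi_j(x),e).
\]
The map $\Pi_j$ is $C$-Lipschitz. Every vertex $v$ in the support of $\Pi_j(x)$ satisfies $d(w_v,w)\le s_j$, so $(\Pi_j(x),e)\in\cB_j$.

The set $X_j$ meets only $X_{j-1}$ and $X_{j+1}$ among the other sets. If $x\in X_j\cap X_{j+1}$, then $\Pi_j(x)=\pi_j(w)$ and $\Pi_{j+1}(x)=\tau_j\pi_j(w)$. Moreover $(\Pi_j(x),e)\in\cB_j^+$ and $(\Pi_{j+1}(x),e)\in\cB_{j+1}^-$. Both definitions of $\bar f(x)$ therefore give $g_{j+1}(\tau_j\pi_j(w),e)$, and $\bar f$ is well defined on the complement of $Z$. We put $\bar f=f$ on $Z$.

Since $h_j$ follows $f$ and $d(x,Z)\ge3s_j$ on $X_j$, we have $d(\bar f(x),f(z))\le Cd(x,z)$ for all $x\notin Z$ and $z\in Z$. Now let $x,x'\notin Z$ with $d(x,Z)\le d(x',Z)$, and choose $j$ with $3s_j\le d(x,Z)<3s_{j+1}$. If $d(x,x')$ is at most a sufficiently small multiple of $s_j$, then $x,x'\in X_j$ and $|\Pi_j(x)-\Pi_j(x')|<2s_j$, so \eqref{eq:cells} applies. Otherwise $d(x,Z)\le Cd(x,x')$, and we compare $\bar f(x)$ and $\bar f(x')$ with $f(z)$ for some $z\in Z$ with $d(x,z)\le2d(x,Z)$. Thus $\bar f$ is $C$-Lipschitz.
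\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check that $(\R^p\times G,J^k(\R^n))$ has the extension property. Let $k=1$. Then $\nu_1(\R^p\times G)=p+r-\rho\le n$. The first layer of $\R^p\times G$ has dimension $p+r$. If $p\ge1$, then $p+r\le2(p+r-\rho)-p<2n$, and if $p=0$, then $r<2n$ by assumption. So Proposition~\ref{prop:ext1} applies. If $k\ge2$, apply Proposition~\ref{prop:extk} to $G_1=\R^{n-1-\nu_k(G)}\times G$ and note that $\R\times G_1$ contains $\R^p\times G$. By Theorem~\ref{thm:transfer}, the pair $(W\times G,J^k(\R^n))$ has the extension property. Hence so does $(X\setminus Z,J^k(\R^n))$.

Choose a maximal set $Z'\subset X\setminus Z$ whose distinct points satisfy
\[
 d(x,x')\ge\min\{d(x,Z),d(x',Z)\}.
\]
For $x\in Z'$, pick $z_x\in Z$ with $d(x,z_x)\le2d(x,Z)$ and put $f(x)=f(z_x)$. This extends $f$ to a $7\lambda$-Lipschitz map on $Z\cup Z'$. Extend $f|_{Z'}$ to a $C\lambda$-Lipschitz map $\bar f$ on $X\setminus Z$. By maximality, each $x\in X\setminus Z$ is within $d(x,Z)$ of some $x'\in Z'$. So for $z\in Z$,
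\[
 d(\bar f(x),f(z))\le C\lambda\,d(x,x')+7\lambda\,d(x',z)\le(C+14)\lambda\,d(x,z).
\]
Thus $\bar f$, together with $f$ on $Z$, is the required extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heis}]
The first statement is Proposition~\ref{prop:ext1}, since $\nu_1(\Heis^m)=m$ and $2m<2n$.

For the second, Darboux's theorem gives finitely many compact sets $K_i$ that cover $M$ and have open neighborhoods $U_i$ bilipschitz equivalent to subsets of $\Heis^m$. Let $f:Z\to\Heis^n$ be $\lambda$-Lipschitz, with $Z$ nonempty. Extend $f|_{Z\cap U_1}$ to $U_1$, using a constant from $f(Z)$ if $Z\cap U_1$ is empty, and keep this extension on $K_1$. The resulting map on $Z\cup K_1$ has image of diameter at most $C\lambda$. Since $K_1$ is at positive distance from $M\setminus U_1$, this map is $C\lambda$-Lipschitz. Repeat the step for each $K_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
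The positive statements follow from Theorems~\ref{thm:heis} and~\ref{thm:main}. If $p\ge0$ and $p+m>n$, then $\R^p\times\Heis^m$ contains a bilipschitz copy of $\R^{n+1}$, so the extension property fails by \cite{BF}. If $p=0$ and $m=n$ is odd, it fails by \cite[Theorem 1]{BLP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} Z.~M. Balogh and K.~S. F\"assler, \emph{Rectifiability and Lipschitz extensions into the Heisenberg group}, Math. Z. 263 (2009), 673--683.

\bibitem{BLP} Z.~M. Balogh, U.~Lang and P.~Pansu, \emph{Lipschitz extensions of maps between Heisenberg groups}, Ann. Inst. Fourier 66 (2016), 1653--1665.

\bibitem{BD} A.~Bhowmick and M.~Datta, \emph{Existence of horizontal immersions in fat distributions}, arXiv:2007.02058.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{Gray} J.~W. Gray, \emph{Some global properties of contact structures}, Ann. of Math. 69 (1959), 421--450.

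\bibitem{G86} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{G96} M.~Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem{K} M.~D. Kirszbraun, \emph{\"Uber die zusammenziehende und Lipschitzsche Transformationen}, Fund. Math. 22 (1934), 77--108.

\bibitem{LS} U.~Lang and T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. 2005, no.~58, 3625--3655.

\bibitem{LR} E.~Le Donne and T.~Rajala, \emph{Assouad dimension, Nagata dimension, and uniformly close metric tangents}, Indiana Univ. Math. J. 64 (2015), 21--54.

\bibitem{McS} E.~J. McShane, \emph{Extension of range of functions}, Bull. Amer. Math. Soc. 40 (1934), 837--842.

\bibitem{Po} V.~Po\'enaru, \emph{On regular homotopy in codimension 1}, Ann. of Math. 83 (1966), 257--265.

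\bibitem{RW} S.~Rigot and S.~Wenger, \emph{Lipschitz non-extension theorems into jet space Carnot groups}, Int. Math. Res. Not. 2010, no.~18, 3633--3648.

\bibitem{Wa} B.~Warhurst, \emph{Jet spaces as nonrigid Carnot groups}, J. Lie Theory 15 (2005), 341--356.

\bibitem{WY} S.~Wenger and R.~Young, \emph{Lipschitz extensions into jet space Carnot groups}, Math. Res. Lett. 17 (2010), 1137--1149.

\bibitem{Wh} H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}

\end{document}
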